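\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\p{\mathfrak{p}}
\newcommand\m{\mathfrak{m}}
\newcommand\an{\mathrm{an}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Galois orbits of torsion parameters on elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC 11G05 (primary), 11B39, 11R09, 14G40 (secondary)}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over the function field of a curve defined over a number field, and let $P$ be a point of infinite order. We study the Galois action on the set of parameters at which $P$ specializes to a point of order $N$. Suppose that at some discrete valuation $E$ has supersingular reduction and $P$ keeps infinite order. We bound the number of orbits by an explicit local invariant, for all $N$ with transitive monodromy outside a very sparse set. This gives non-isotrivial elliptic divisibility sequences with irreducible terms at almost all prime indices, a case left open by Ingram, Mah\'e, Silverman, Stange and Streng. For the Legendre sections of Masser and Zannier we obtain a single orbit for almost all odd $N$. For the zeros of the Weierstrass $\wp$-function we obtain a single orbit for all but finitely many $N$.
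\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth, projective, geometrically irreducible curve over a number field $K$, let $E$ be an elliptic curve over $K(C)$, and let $P \in E(K(C))$ have infinite order. The parameters at which $P$ specializes to a torsion point play the part of roots of unity in many problems on unlikely intersections; see for example \cite{mz, bicyclotomic, stoll}. Their heights, multiplicities and distribution are well understood \cite{cdmz, dm, specialization, uu}. Much less is known about their fields of definition, that is, about an analogue of the irreducibility of cyclotomic polynomials. In this paper we prove such an analogue under a local hypothesis. We assume throughout that the $j$-invariant of $E$ is non-constant.

\begin{definition}
A \textbf{torsion parameter of order $N$} is a point $t \in C(\overline K)$ such that the fiber $E_t$ is smooth and the specialization $P_t$ has order exactly $N$. We write $Z_N$ for the finite set of these points. By a \textbf{Galois orbit} we mean an orbit of $\Gal(\overline K/K)$.
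\end{definition}

The sets $Z_N$ are the primitive parts of the \emph{elliptic divisibility sequence} $(D_{NP})$, where $D_{NP}$ is the pull-back to $C$ of the zero section by the section $NP$. Ingram, Mah\'e, Silverman, Stange and Streng \cite{imsss} studied the function field analogue of the Mersenne prime problem, which asks whether $D_{qP}-D_P$ is irreducible over $K$ for infinitely many primes $q$. They proved this for a class of constant curves $E$ and left the non-isotrivial case open. Their problem is the case of prime order in the following question.

\begin{question} \label{mainquestion}
When is $Z_N$ a single Galois orbit?
\end{question}

To state our main result, write $(E,P)$ in Tate normal form:
\begin{equation} \label{tate}
y^2 + Axy + By = x^3 + Bx^2, \qquad P = (0,0),
\end{equation}
with uniquely determined $A, B \in K(C)$. Let $w$ be a discrete valuation of $K(C)$ with value group $\Z$ and residue field $k$ of characteristic $p > 0$. Let $k_0$ be the algebraic closure of $\F_p$ in $k$, and denote reduction by a tilde.

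\begin{definition}
We call $w$ \textbf{supersingular for $(E,P)$} if $E$ has good supersingular reduction at $w$ and $\tilde P$ has infinite order. The \textbf{degree} of $w$ is then $\delta = [k : k_0(\tilde A, \tilde B)]$.
\end{definition}

We show in Section \ref{valuations} that $\delta$ is defined and finite, and that such valuations are common. We say that $E$ has \emph{transitive monodromy at level $N$} if the absolute Galois group of $\overline K(C)$ acts transitively on the pairs $\pm Q$ of points of order $N$. The monodromy group of $E$ has finite index in $\SL_2(\Z)$, so this holds for all $N$ prime to some fixed integer. Finally, let $o_p(N)$ be the multiplicative order of $p$ modulo the prime-to-$p$ part of $N$.

\begin{theorem} \label{main}
Let $w$ be supersingular for $(E,P)$, with residue characteristic $p$ and degree $\delta$, and put $e = w(p)$. There is a constant $c>0$ with the following property. Suppose that $N \geq 2$, that $E$ has transitive monodromy at level $N$, and that
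\begin{equation} \label{order}
o_p(N) \geq c \log N.
\end{equation}
Then $Z_N$ consists of at most $e\delta$ Galois orbits, and of at most $\delta$ if $p \nmid N$.
\end{theorem}

A slightly more precise statement is Theorem \ref{fullmain}. Condition \eqref{order} fails for only $O(T^{\epsilon})$ integers $N \leq T$, and for only $O((\log T)^2)$ primes (Lemma \ref{orders}).

\begin{corollary} \label{edscor}
If $(E,P)$ has a supersingular valuation of degree $\delta$, then $D_{qP} - D_P$ is a sum of at most $\delta$ irreducible divisors over $K$ for all primes $q \leq T$, with $O((\log T)^2)$ exceptions. For example, if $E$ is the curve $y^2 = x^3 + t^3x + t^4$ over $\Q(t)$ and $P = (0,t^2)$, then $D_{qP}-D_P$ is irreducible for almost all primes $q$.
\end{corollary}

The best-known torsion parameters are those of the points with abscissas $2$ and $3$ on the Legendre curve, which Masser and Zannier studied in \cite{mz}. Theorem \ref{main} applies to both, with $\delta = 1$.

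\begin{corollary} \label{legendrecor}
Let $\alpha$ be an integer congruent to $2$ or $3$ modulo $4$. There is $c>0$ such that for every odd $N \geq 3$ with $o_2(N) \geq c\log N$, the numbers $\lambda \neq 0,1$ for which the points with abscissa $\alpha$ on $y^2 = x(x-1)(x-\lambda)$ have order $N$ are the roots of one irreducible polynomial over $\Q$.
\end{corollary}

When there are supersingular valuations in two different characteristics, the exceptional set becomes finite. This happens in another classical example.

\begin{corollary} \label{wpcor}
For all sufficiently large $N$, the $j$-invariants of the complex tori on which the zeros of the Weierstrass function $\wp$ have order $N$ are the roots of one irreducible polynomial over $\Q$.
\end{corollary}

Some restrictions are needed for a single orbit. If $P = 2Q$ with $Q \in E(K(C))$ and $N$ is odd, then $Z_N$ splits according to whether $Q_t$ has order $N$ or $2N$. On the Legendre curve with $N$ even, $Z_N$ splits according to the value of $(N/2)P_t$. In the first case $\delta>1$, and in the second the monodromy is not transitive. On the other hand, we have no reason to think that \eqref{order} or the existence of $w$ is necessary. We prove nothing for pairs without a supersingular valuation, and Corollary \ref{legendrecor} leaves out orders such as $N = 2^k-1$.

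The proof plays a local fact against a global one. Locally, consider the parameters that reduce to the curve over $\overline\F_p$ determined by $w$. A form of Eisenstein's criterion shows that those with a given reduced pair $(\tilde E_t, \tilde P_t)$ make up few orbits under inertia. Frobenius acts on a supersingular curve as an integer, so a whole local orbit lies over a single residue disc of a suitable quotient of the modular curve $X_1(N)$. Globally, the arithmetic Hodge index theorem forces any two Galois orbits to be spread over these discs in nearly the same way, with an error governed by $\log N$. When the local orbits are much longer than $\log N$, some disc meets all the Galois orbits under consideration, and the local count applies.

\section{Supersingular valuations} \label{valuations}

In this section we restate the hypotheses of Theorem \ref{main} in forms that are easy to check. We begin by recalling the Tate normal form.

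Let $\mathcal E$ be an elliptic curve over a local ring, and let $Q$ be a section whose reduction does not have order $1$, $2$ or $3$. Move $Q$ to the origin in a Weierstrass equation. Then $a_3$ is a unit, so we can arrange that $a_4=0$. Then $a_2$ is a unit, so we can rescale to get $a_2=a_3$. The resulting equation \eqref{tate} is unique. Thus such pairs have the fine moduli space
$$
M = \Spec \Z[A,B,1/\Delta], \qquad \Delta = -B^3\bigl((A^2+4B)^2 - 9A(A^2+4B) + 8A^3 + 27B\bigr).
$$
The supersingular locus of $M$ in characteristic $p$ is a smooth curve, because the Hasse invariant has simple zeros \cite[Section 12.4]{km}. It is given by $A=0$ when $p=2$, and by $A^2+4B=0$ when $p=3$.

For a curve $y^2=f(x)$, with $f$ a monic cubic, and a point with abscissa $x_0$, the changes of variable above give
\begin{equation} \label{formulas}
A = \frac{f'(x_0)\,d}{2f(x_0)}, \qquad B = \frac{d^3}{4f(x_0)}, \qquad \text{where} \quad d = \frac{f''(x_0)}{2} - \frac{f'(x_0)^2}{4f(x_0)}.
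\end{equation}
The ordinate does not appear. So if only $f$ and $x_0$ are defined over $K(C)$, we may take for $(E,P)$ the quadratic twist \eqref{tate}. This changes $Z_N$ for only finitely many $N$.

\begin{proposition} \label{charprop}
Let $w$ be a discrete valuation of $K(C)$ with residue characteristic $p$. The following are equivalent:
\begin{enumerate}
\item[$(a)$] $w$ is supersingular for $(E,P)$.
\item[$(b)$] $A$ and $B$ are integral at $w$, the point $(\tilde A,\tilde B)$ lies on the supersingular locus of $M$, and one of its coordinates is transcendental over $\F_p$.
\end{enumerate}
When they hold, $\delta$ is finite and $w$ is the valuation of a component of a closed fiber of some normal model of $C$.
\end{proposition}

\begin{proof}
Under either condition, \eqref{tate} is a smooth model at $w$, by the uniqueness of the normal form. If $\tilde A$ and $\tilde B$ are algebraic over $\F_p$, then $\tilde P$ is torsion. The converse also holds, since a supersingular curve and its torsion points can be defined over $\overline\F_p$. This proves the equivalence. Now let $z \in \{A,B\}$ have transcendental reduction. Then $w$ extends a Gauss valuation of $K(z)$, and the last two claims follow by normalizing the $z$-line in $K(C)$.
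\end{proof}

Here are two sources of examples. First, let $f = x^3+ax+b$ with $a,b,x_0 \in \Z[t]$. Modulo $3$, \eqref{formulas} becomes $A = a^3/f(x_0)^2$ and $B=-A^2$. Hence the $3$-adic Gauss valuation is supersingular whenever the reduction of $a^3/f(x_0)^2$ is defined and non-constant, and $\delta$ is the degree of this rational function. Second, let $C$ be birational to a plane curve $G(A,B)=0$ with $G \in \Z[A,B]$, and suppose that $A$ divides $G \bmod 2$ exactly once. Then the local ring of $\Z[A,B]/(G)$ at the prime $(2,A)$ defines a supersingular valuation with $e=\delta=1$.

We turn to condition \eqref{order}.

\begin{lemma} \label{orders}
Let $c>0$ and $\epsilon>0$.
\begin{enumerate}
\item For a fixed prime $p$, the inequality $o_p(N) < c\log N$ holds for $O(T^\epsilon)$ integers $N \leq T$, and for $O((\log T)^2)$ primes $N \leq T$.
\item Only finitely many $N$ satisfy both $o_2(N)<c\log N$ and $o_3(N)<c\log N$.
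\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $N$ is a power of $p$ times a divisor of $p^k-1$ for some $k \leq c\log T$. Each such $p^k-1$ has $O(T^{\epsilon/2})$ divisors and $O(\log T)$ prime factors.

In (2), put $k=o_2(N)$ and $l=o_3(N)$, and write $N = 2^a3^bN''$ with $N''$ prime to $6$. From $3^b \mid 2^k-1$ we get $3^b \leq 3k$, and from $2^a \mid 3^l-1$ we get $2^a \leq 4l$. Hence $N \leq 12kl\gcd(2^k-1,3^l-1)$. Corvaja and Zannier \cite{cz} proved that this greatest common divisor is $O(\max(2^k,3^l)^\eta)$ for every $\eta>0$. Taking $\eta$ small gives $N = O(N^{1/2}(\log N)^2)$.
\end{proof}

\section{Applications and earlier results} \label{applications}

\subsection{Elliptic divisibility sequences}

Following \cite{imsss}, a divisor is called irreducible over $K$ if it is the sum of the points of one Galois orbit, each taken once.

\begin{proof}[Proof of Corollary \ref{edscor}]
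Multiplication by $q$ is \'etale on the N\'eron model of $E$ over $C$. So $D_{qP}-D_P$ is supported at the points where $P$ has order $q$ in the fiber of that model. Each singular fiber contributes for at most one $q$. By Theorem \ref{known}(2) below, $D_{qP}-D_P$ is therefore the sum of the points of $Z_q$ once $q$ is large. The monodromy is transitive at large prime level, so the first claim follows from Theorem \ref{main} and Lemma \ref{orders}(1). The example is a quadratic twist of $y^2=x^3+tx+t$ with $x_0=0$. Here $a^3/f(x_0)^2=t$, so the $3$-adic Gauss valuation has $e=\delta=1$.
\end{proof}

\subsection{The Legendre family}

Stoll \cite{stoll} showed that the torsion parameters of a constant abscissa are strongly constrained $2$-adically. The valuation that we use also lies over $2$.

\begin{proof}[Proof of Corollary \ref{legendrecor}]
Put $n=\alpha(\alpha-1)$ and $m=2\alpha-1$, so that $n \equiv 2 \pmod 4$ and $m^2=4n+1$. Define a new coordinate $\nu$ on the $\lambda$-line, and two functions $h$ and $g$, by
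$$
\alpha-\lambda = nh, \qquad h = m-2\nu, \qquad g = \nu^2-n.
$$
For $f=x(x-1)(x-\lambda)$ we have
$$
f(\alpha)=n^2h, \qquad f'(\alpha) = 2n(2n+1-m\nu), \qquad f''(\alpha)/2 = m+nh.
$$
Then \eqref{formulas} gives $d=-g/h$ and
$$
A = -\frac{(2n+1-m\nu)\,g}{nh^2}, \qquad B = -\frac{g^3}{4n^2h^4}.
$$
Let $z=g^3/16$, so that $[\Q(\nu):\Q(z)]=6$, and let $w$ extend the $2$-adic Gauss valuation of $\Q(z)$. Then $w(g)=\frac43w(2)$. This exceeds $w(n)$, so $w(\nu)=\frac12w(2)$. The ramification index of $w$ over $\Q(z)$ is therefore $6$, and the residue field is $\F_2(\tilde z)$. Since $\tilde h=1$, we find $\tilde A=0$ and $\tilde B=\tilde z$. By Proposition \ref{charprop}, $w$ is supersingular of degree $1$.

The group $\Gamma(2)$ maps onto $\SL_2(\Z/N\Z)$ for odd $N$, so the monodromy is transitive at these levels. Theorem \ref{main} gives at most one orbit, and $Z_N$ is non-empty by Theorem \ref{known}(4). Enlarging $c$ removes any finite set of $N$.
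\end{proof}

\subsection{The zeros of $\wp$}

For this application we use the finer count of Theorem \ref{fullmain}, and the notion of type introduced at the start of Section \ref{proofs}.

\begin{proof}[Proof of Corollary \ref{wpcor}]
When $j=0$ or $1728$, the zeros of $\wp$ have order $3$ or $2$. Every other curve is isomorphic to $y^2=x^3+tx+t$, where $j=6912t/(4t+27)$, and the zeros of $\wp$ are the points with $x=0$. Since $\Q(t)=\Q(j)$, the monodromy is transitive at every level. We saw above that there is a supersingular valuation over $3$ with $e=\delta=1$. So $Z_N$ is one orbit if $o_3(N) \geq c\log N$. By Lemma \ref{orders}(2), it remains to treat the case $o_2(N) \geq c\log N$.

Put $z=-t/16$. Then \eqref{formulas} gives $A=2z$ and $B=-z^2$. The $2$-adic Gauss valuation of $\Q(z)$ is supersingular with $e=1$ and $\delta=2$, and $k/k_0(\tilde A,\tilde B)$ is purely inseparable. By Theorem \ref{fullmain}, it suffices to show that the parameters of a given type form at most one orbit under inertia. For even $N$ this is Lemma \ref{local}(3).

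For odd $N$, Lemma \ref{local}(1) shows that there are at most two parameters of a given type. So it suffices to show that neither is fixed by inertia. At such a parameter $z$ is a $2$-adic unit, and $P_t=2Q$ for a multiple $Q$ of $P_t$. By the duplication formula for \eqref{tate}, the abscissa $x \in \Q_2(z)$ of $Q$ satisfies
$$
(x^2+z^3)^2 = 2z^4x.
$$
Hence $x$ is a unit and $2x$ is a square. It follows that $\Q_2(z)$ is ramified over $\Q_2$, as required.
\end{proof}

\subsection{Earlier results on torsion parameters} \label{prior}

The closest earlier result that we know is \cite[Theorem 5]{imsss}. It states that $D_{qP}-D_P$ is irreducible for a set of primes $q$ of positive lower density, provided that $E$ is constant and has no complex multiplication, $P$ is non-constant, and $D_P$ is irreducible of prime degree. The proof uses the Galois action on $E[q]$ over $K$, which is not available when $j$ varies. For non-constant $j$, the transcendence estimates of David \cite{david} give $[K(t):K] \gg N/\log N$ for $t \in Z_N$. By comparison, $Z_N$ has on the order of $N^2$ elements.

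We will use the following known facts.

\begin{theorem} \label{known}
Let $(E,P)$ be as in the introduction.
\begin{enumerate}
\item \textup{(Silverman \cite{specialization})} The torsion parameters have bounded height.
\item \textup{(Corvaja--Demeio--Masser--Zannier \cite[Section 2]{cdmz}, Ulmer--Urz\'ua \cite{uu})} For all large $N$, the section $P$ meets the curve $E[N]$ transversally above every point of $Z_N$.
\item \textup{(DeMarco--Mavraki \cite[Corollary 1.2]{dm})} For each place $v$ of $K$ there is a probability measure $\mu_v$ on the Berkovich curve $C_v^{\an}$ such that the Galois orbits of any sequence of distinct torsion parameters become equidistributed for $\mu_v$.
\item \textup{(\cite[Theorem 7]{imsss})} The set $Z_N$ is non-empty for all large $N$.
\end{enumerate}
\end{theorem}

Two of our techniques also have precedents. Bost \cite{bost} applied the arithmetic Hodge index theorem to Green functions supported near a divisor in order to prove connectedness theorems. Spreading each point of a Galois orbit over a small circle and bounding the resulting energy is the method of Favre and Rivera-Letelier \cite{frl}. We combine these on a curve that varies with $N$.

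\section{Proof of the main theorem} \label{proofs}

Throughout this section $w$, $p$, $\delta$ and $e$ are as in Theorem \ref{main}, and constants never depend on $N$. Write $N=p^aN'$ with $p \nmid N'$. Condition \eqref{order} gives $N' \geq c\log 2$, so we may assume that $N'$ is larger than any given constant.

Let $\p$ be the prime of $K$ below $w$, and embed $\overline K$ in $\C_p$ accordingly. By Proposition \ref{charprop} and resolution of singularities, $C$ has a regular projective model $\mathcal C$ at $\p$ on which $w$ belongs to a component of the special fiber, and on which $A$, $B$ and $j$ extend to morphisms to $\PP^1$. We extend scalars to a finite unramified extension $F$ of $K_\p$, chosen so that:
\begin{itemize}
\item there is a geometrically irreducible component $\Gamma$ above $w$;
\item the constant value $j_0$ of $j$ on $\Gamma$ is the invariant of an elliptic curve $E_0$ over the residue field of $F$;
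\item the Frobenius endomorphism of $E_0$ is multiplication by $p^f$ for some $f \geq 1$.
\end{itemize}
The last condition can be met because $E_0$ is supersingular.

Suppose that $t \in Z_N$ reduces to a point of $\Gamma$. Then $E_t$ has potentially good reduction $E_0$, and $P_t$ reduces to a point $Q$ of order $N'$, since $E_0$ has no points of order $p$. As $N' \geq 4$, the point $(A(t),B(t))$ is integral and reduces to the point of $M(\overline\F_p)$ that classifies $(E_0,Q)$. We call this point the \emph{type} of $t$. Parameters that do not reduce to $\Gamma$ have no type.

Call a closed point of $\Gamma$ \emph{general} if it is smooth on $\Gamma$ and lies on no other component. The type of $t$ depends only on its reduction, and it determines $N'$. So for large $N'$, every $t \in Z_N$ that has a type reduces to a general point.

Our first lemma is the local count. Part (2) is a geometric form of the generalized Eisenstein criterion of Jones and Levy \cite[Lemma 4.1]{joneslevy}, which bounds the number of factors by the valuation of the constant term.

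\begin{lemma} \label{local}
Let $N'$ be large, and let $W$ be the set of $t \in Z_N$ of a given type. Let $I$ be the inertia group of $F$.
\begin{enumerate}
\item If $p \nmid N$, then $W$ has at most $e\delta$ elements and at most $\delta$ orbits under $I$.
\item If $p \mid N$, then $W$ has at most $e\delta$ orbits under $I$.
\item If $p \mid N$ and $e=1$, then the number of orbits is at most the separable degree of $k/k_0(\tilde A,\tilde B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi \in M(\overline\F_p)$ be the type. Near $\xi$, the multiple $N'\cdot(0,0)$ of the universal point lies in the formal group; let $\tau$ be its parameter. Let $S$ be the smooth curve $j=j_0$ in $M_{\overline\F_p}$, with its reduced structure. The map $Q \mapsto (E_0,Q)$ sends an open subset of $E_0$ onto $S$, and $\tau$ pulls back to a function with simple zeros because multiplication by $N'$ is \'etale. So $\tau$ is a uniformizer of $S$ at $\xi$. The rational map $(A,B)$ from $\Gamma$ to $S$ has degree $\delta$. Hence, if $\delta_z$ is the order of vanishing of $\tau|_\Gamma$ at a point $z \in \Gamma(\overline\F_p)$ above $\xi$, then $\sum_z \delta_z \leq \delta$.

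Each such $z$ is general. Let $R$ be the completed strict henselization of $\mathcal C$ at $z$, with maximal ideal $\m$. It is regular of dimension two, and hence factorial. If $\pi \in R$ is an equation for $\Gamma$, then $p$ is a unit times $\pi^e$. So $R/(\pi,\tau)$ has length $\delta_z$, and $R/(p,\tau)$ has length $e\delta_z$. Distinct $I$-orbits of points reducing to $z$ give distinct height one primes of $R$.

If $p \nmid N$, the primes that come from $W$ divide $\tau$. Each contributes at least $1$ to the length of $R/(\pi,\tau)$, and at least the size of its orbit to the length of $R/(p,\tau)$. Summing over $z$ gives (1).

If $p \mid N$, then $N'P_t$ has order $p^a$ for $t \in W$. The primes that come from $W$ therefore divide
$$
\phi = \frac{[p^a](\tau)}{[p^{a-1}](\tau)} \in R.
$$
We have $\phi \equiv p \pmod \tau$, so $R/(\phi,\tau)$ has length $e\delta_z$. Each prime factor of $\phi$ contributes at least $1$ to this length, which gives (2).

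Finally, the quadratic coefficient of the series $[p]$ lies in $\m$, because $E_0$ is supersingular. Thus $\phi \equiv p \pmod{\m^2}$. If $e=1$, then $p \notin \m^2$, and $\phi$ is irreducible. There is then at most one orbit for each $z$, which gives (3).
\end{proof}

For a point $y$ of the Berkovich curve $C_\p^{\an}$ over $\C_p$, put $\chi(y) = -\log|\pi(y)|$, where $\pi$ is a local equation for $\Gamma$ at the reduction of $y$. This is the model function of $\Gamma$. It is continuous, piecewise affine on a finite graph $\Sigma$ containing no classical point, and locally constant off $\Sigma$. It is positive at the points that reduce to $\Gamma$ and zero elsewhere, and it is invariant under $\Gal(\overline F/F)$.

\begin{lemma} \label{mass}
There is $c_1>0$ such that $\sum_{t \in O}\chi(t)^2 \geq c_1|O|$ for all large $N$ and every Galois orbit $O \subset Z_N$.
\end{lemma}

\begin{proof}
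By Theorem \ref{known}(3), it suffices to show that $\int\chi^2\,d\mu_\p>0$. Let $\ell$ be a large prime. There are at least $(\ell^2-1)/24$ classes of pairs $(E_0,Q)$ with $Q$ of order $\ell$, and all but boundedly many are images of general points $z \in \Gamma$. At such a point, the element $\tau$ of the previous proof is a non-unit prime to $p$. So it vanishes at some point $t$ that reduces to $z$, and $\chi(t)=(\log p)/e$. Apart from boundedly many singular fibers, these points lie in $Z_\ell$. Since $|Z_\ell| = O(\ell^2)$, the average of $\chi^2$ over $Z_\ell$ is bounded away from zero. This average tends to $\int\chi^2\,d\mu_\p$.
\end{proof}

We now introduce the auxiliary curve. Write $E$ as $y^2=x^3+a_4x+a_6$ and $P$ as $(x_P,y_P)$. Write $K(C)=K(u,u')$, with $G(u,u')=0$ for an irreducible polynomial $G$. Choose a polynomial $G_1$, divisible by $\partial G/\partial u'$ but not by $G$, such that $a_4$, $a_6$, $x_P$, $y_P$ and the inverse of the discriminant are regular on the open set $U=\{G=0,\ G_1 \neq 0\}$ of $C$. Then $u$ is \'etale on $U$, and $Z_N \subset U$ for large $N$.

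Let $H$ be the subgroup of $(\Z/N'\Z)^*$ generated by $-1$ and $p^f$, so that $|H| \geq o_p(N)/f$. Let $Y \to U$ be the finite \'etale cover whose fiber over $t$ is the set of $H$-orbits of points of order $N'$ on $E_t$, and let $X$ be its smooth completion. From now on we assume that the monodromy is transitive at level $N$. Then $X$ is geometrically connected. Each $t \in Z_N$ lifts to a point $x_t \in Y$, given by the prime-to-$p$ component of $P_t$. This lifting commutes with the Galois action.

For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual real or $\ell$-adic absolute value, and put $n_v=[L_v:\Q_v]/[L:\Q]$. For each place $v$ of $K$ we fix an embedding of $\overline K$ in $\C_v$. By a \emph{disc of radius $R$ at $x_t$} we mean the image of an analytic section of $u : Y_v^{\an} \to \mathbb A^1$ that passes through $x_t$ and is defined on $|u-u(t)|_v<R$. At infinite places we require the section to extend to a larger radius.

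\begin{lemma} \label{discs}
For large $N$, there is at each place $v$ of $K$ a family of pairwise disjoint discs $B_{t,v}$ at the points $x_t$, $t \in Z_N$, with radii $R_{t,v} \leq 1$, such that
$$
\sum_v n_v \sum_{t \in O} \log\frac{1}{R_{t,v}} \leq c_2|O|\log N
$$
for every Galois orbit $O \subset Z_N$.
\end{lemma}

\begin{proof}
Fix $t \in Z_N$. Until the last paragraph, $v$ runs over the places of $L=K(t)$. Call a family of numbers $r_v \in (0,1]$ \emph{admissible} if almost all equal $1$ and $\sum n_v\log(1/r_v) = O(\log N)$, uniformly in $N$ and $t$. We need two estimates.

First, suppose that rational functions are computed from the coordinates and from constants by $O(\log N)$ arithmetic operations. Suppose that at a given $L$-point no division by zero occurs and all intermediate values have bounded height. We claim that on polydiscs of admissible radii about this point, no division by zero occurs and every value changes by at most $1$. Indeed, consider an operation whose inputs at the point are $\beta$ and $\beta'$. Let
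$$
\Lambda_v = \epsilon_v \max(1,|\beta|_v,|\beta|_v^{-1})\max(1,|\beta'|_v,|\beta'|_v^{-1}),
$$
where inverses of zero are omitted, and $\epsilon_v$ is $16$ at infinite places and $1$ at finite places. If the inputs change by at most $\eta<\Lambda_v^{-1}$, then the output is defined and changes by at most $\Lambda_v^2\eta$. Moreover, $\sum n_v\log\Lambda_v$ is bounded. So we may take for $r_v$ the product of the numbers $\Lambda_v^{-2}$ over all operations.

Second, let $k \leq 4$, and let $\theta$ be a $k$-tuple of power series in $k$ variables over $L$. Suppose that $\theta$ vanishes at the origin and has Jacobian determinant $J \neq 0$ there. Suppose also that it converges and is bounded by $1$ on open polydiscs of admissible radii $r_v$. Put $\eta_v=\gamma_v|J|_vr_v^k$, where $\gamma_v$ is $1$ at finite places and a small absolute constant at infinite places. Then $\eta_v \leq 1$ by Cauchy's estimates. By Newton's method, $\theta$ is injective on the polydisc of radius $\eta_vr_v$, and its local inverse maps the polydisc of radius $\eta_v^2$ analytically into that of radius $r_v$. The product formula for $J$ shows that the family $(\eta_v)$ is admissible.

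Now let $\Phi(u,u',x,y)$ be the rational function that computes $x((N-1)Q)-x(Q)$, for $Q=(x,y)$, by $O(\log N)$ doublings and additions of $Q$. At the point $(t,P_t)$, only the multiples $iP_t$ with $0<i<N$ occur, so no denominator vanishes. The height of $t$ is bounded by Theorem \ref{known}(1). Hence so are the heights of the coordinates of all torsion points of $E_t$, by the comparison of Weil and canonical heights \cite{difference}. The first estimate therefore applies to $1/G_1$, to $\Psi(u,u')=\Phi(u,u',x_P,y_P)$, and to the components of
$$
\theta = \bigl(u-u(t),\ G,\ y^2-x^3-a_4x-a_6,\ \Phi\bigr).
$$
We use common admissible radii for all of them.

The derivative of $\Phi$ at $P_t$ along the vector field $2y\,d/dx$ of $E_t$ is $-2Ny(P_t)$, which is not zero. So the Jacobian of $\theta$ does not vanish. Restricting the inverse of $\theta$ to the first axis gives analytic functions $u'(u)$ and $Q(u)$ on discs of admissible radii. We have $NQ(u)=O$ near the center, and so $Q(u)$ has order $N$ throughout. This gives discs at $x_t$.

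The function $\Psi(u,u'(u))$ is bounded by $1$ on these discs, and it vanishes wherever $(u,u'(u)) \in Z_N$. It has a simple zero at the center, by Theorem \ref{known}(2). By the second estimate with $k=1$, we can pass to smaller admissible radii for which the discs contain no point $x_{t'}$ with $t' \neq t$.

Do this for one $t$ in each Galois orbit, and transport the result to the conjugates. Then divide all radii at infinite places by $3$. If two of the resulting discs met, the two sections would agree on the smaller one. Its center would then lie in the larger disc as it was before this division, which is impossible. The bound on the radii follows from admissibility.
\end{proof}

Define a \emph{packet} to be an orbit of $H \times \Aut(E_0)$ on the points of order $N'$ of $E_0$. The curve $X$ maps to the coarse modular curve $X_1(N')/H$, which is proper over $\Z[1/N']$, and the packets are the $\overline\F_p$-points of this curve above $j_0$. For a packet $s$, let $V_s$ be the set of points of $X_\p^{\an}$ whose image reduces to $s$. The sets $V_s$ are open and disjoint, and their union is the locus where $j$ reduces to $j_0$.

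Let $\chi_s$ be the pull-back of $\chi$ on $V_s$, extended by zero. It is continuous, because $\chi$ vanishes wherever $j$ does not reduce to $j_0$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Dirichlet form and its semi-norm (see \cite{thuillier} for the non-archimedean theory). The functions $\chi_s$ are pairwise orthogonal. A packet contains at most $|\Aut(E_0)| \leq 24$ orbits of $H$, so $V_s$ has degree at most $24$ over its image in $C_\p^{\an}$. Since pull-back multiplies energy by the degree,
\begin{equation} \label{energy}
\|\chi_s\|^2 \leq 24\|\chi\|^2.
\end{equation}

The next proposition is the global step. Its point is that $c_3$ does not depend on $N$, although $X$ does.

\begin{proposition} \label{sieve}
Let $N$ be large, and let $\omega : Z_N \to \Q$ be constant on Galois orbits, with $\sum_t\omega(t)=0$. Then
$$
\sum_s\Bigl(\sum_{t \in Z_N}\omega(t)\chi_s(x_t)\Bigr)^2 \leq c_3\log N\sum_{t \in Z_N}\omega(t)^2.
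$$
\end{proposition}

\begin{proof}
Take the discs of Lemma \ref{discs}. The graph $u(\Sigma)$ is finite and contains no classical point, so there is a fixed $\rho>0$ such that it meets no open disc of radius at most $\rho$. After increasing $c_2$, we may assume that $R_{t,\p} \leq \rho$ for all $t$. Then the pull-back of $\chi$ is constant on $B_{t,\p}$. As $B_{t,\p}$ is connected, every $\chi_s$ is constant on it, and hence on its closure.

The divisor $D=\sum\omega(t)(x_t)$ on $X$ has degree zero and is defined over $K$. For each place $v$ of $K$, let $g_v$ be a Green function for $D$ on $X_v^{\an}$. Thus $g_v$ is harmonic off $D$, and $g_v+\omega(t)\log|u-u(t)|_v$ extends continuously to $x_t$, with a value that we call $g_v^*(t)$. The sum $\sum_t\omega(t)g_v^*(t)$ is the local self-intersection of $D$ with respect to the parameters $u-u(t)$; see \cite[Section 5]{gross}. By the Hodge index theorem of Faltings and Hriljac \cite{faltings, hriljac}, the weighted sum of these local terms is a negative multiple of the N\'eron--Tate height of $D$. Here we use that $X$ is geometrically connected. In particular,
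\begin{equation} \label{hodge}
\sum_v n_v\sum_t\omega(t)g_v^*(t) \leq 0.
\end{equation}

Let $h_v$ be obtained from $g_v$ by subtracting $\omega(t)\log(R_{t,v}/|u-u(t)|_v)$ on each $B_{t,v}$. It is continuous. Its Laplacian is $\sum_t\omega(t)\sigma_{t,v}$, where $\sigma_{t,v}$ is the uniform probability measure on the boundary circle of $B_{t,v}$, or the Dirac mass at its boundary point. Because the discs are disjoint, $h_v$ is harmonic on each of them, and $h_v(x_t)=\int h_v\,d\sigma_{t,v}$. Since $g_v^*(t)=h_v(x_t)+\omega(t)\log R_{t,v}$, we get
$$
\sum_t\omega(t)g_v^*(t) = \|h_v\|^2+\sum_t\omega(t)^2\log R_{t,v}.
$$
Insert this in \eqref{hodge}, and discard the non-negative terms $\|h_v\|^2$ with $v \neq \p$. Lemma \ref{discs} then gives
$$
n_\p\|h_\p\|^2 \leq c_2\log N\sum_t\omega(t)^2.
$$
On the other hand,
$$
\langle h_\p,\chi_s\rangle = \sum_t\omega(t)\int\chi_s\,d\sigma_{t,\p} = \sum_t\omega(t)\chi_s(x_t).
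$$
The proposition follows from Bessel's inequality and \eqref{energy}.
\end{proof}

\begin{theorem} \label{fullmain}
There is $c>0$ with the following property. Let $N \geq 2$ satisfy \eqref{order}, and suppose that $E$ has transitive monodromy at level $N$. Let $1 \leq r \leq e\delta$, and suppose that the elements of $Z_N$ of any given type form at most $r$ orbits under the inertia group of $F$. Then $Z_N$ consists of at most $r$ Galois orbits.
\end{theorem}

\begin{proof}
By a \emph{local orbit} we mean an orbit of $\Gal(\overline F/F)$ on the elements of $Z_N$ that have a type, that is, on those with $\chi(t)>0$. If $t$ has type $(E_0,Q)$, then its image under a lift of Frobenius has type $(E_0,p^fQ)$. So the points $x_t$ of a local orbit lie in one set $V_s$, and the orbit contains elements of every type belonging to the packet $s$. This has two consequences:
\begin{enumerate}
\item[$(a)$] every local orbit has at least $|H|/24$ elements;
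\item[$(b)$] every $V_s$ contains at most $r$ local orbits.
\end{enumerate}

Suppose that $Z_N$ contains distinct Galois orbits $O_0,\ldots,O_r$, numbered so that $O_0$ is the smallest. Put
$$
m_i(s) = \frac{1}{|O_i|}\sum_{t \in O_i}\chi_s(x_t).
$$
The function $\chi$ is non-negative and constant on local orbits. So $(a)$ and Lemma \ref{mass} give
\begin{equation} \label{lower}
\sum_s m_0(s)^2 \geq \frac{|H|}{24|O_0|^2}\sum_{t \in O_0}\chi(t)^2 \geq \frac{c_1|H|}{24|O_0|}.
\end{equation}
By $(b)$, whenever $m_0(s) \neq 0$ there is some $i \geq 1$ with $m_i(s)=0$. For each $i \geq 1$, apply Proposition \ref{sieve} to the function $\omega$ equal to $1/|O_0|$ on $O_0$, to $-1/|O_i|$ on $O_i$, and to zero elsewhere. We obtain
\begin{equation} \label{upper}
\sum_s m_0(s)^2 \leq \sum_{i=1}^r\sum_s\bigl(m_0(s)-m_i(s)\bigr)^2 \leq \frac{2rc_3\log N}{|O_0|}.
\end{equation}
Comparing \eqref{lower} with \eqref{upper} gives
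$$
o_p(N) \leq f|H| \leq \frac{48fe\delta c_3}{c_1}\log N.
$$
This contradicts \eqref{order} when $c$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{local}, Theorem \ref{fullmain} applies with $r=e\delta$, and with $r=\delta$ when $p \nmid N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bost}
J.-B. Bost.
\newblock Potential theory and Lefschetz theorems for arithmetic surfaces.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 32:241--312, 1999.

\bibitem{cdmz}
P. Corvaja, J. Demeio, D. Masser, and U. Zannier.
\newblock On the torsion values for sections of an elliptic scheme.
\newblock arXiv:1909.01253.

\bibitem{cz}
P. Corvaja and U. Zannier.
\newblock A lower bound for the height of a rational function at $S$-unit points.
\newblock {\em Monatsh. Math.}, 144:203--224, 2005.

\bibitem{david}
S. David.
\newblock Points de petite hauteur sur les courbes elliptiques.
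\newblock {\em J. Number Theory}, 64:104--129, 1997.

\bibitem{dm}
L. DeMarco and N.~M. Mavraki.
\newblock Variation of canonical height and equidistribution.
\newblock {\em Amer. J. Math.}, 142:443--473, 2020.

\bibitem{faltings}
G. Faltings.
\newblock Calculus on arithmetic surfaces.
\newblock {\em Ann. of Math. (2)}, 119:387--424, 1984.

\bibitem{frl}
C. Favre and J. Rivera-Letelier.
\newblock \'Equidistribution quantitative des points de petite hauteur sur la droite projective.
\newblock {\em Math. Ann.}, 335:311--361, 2006.

\bibitem{gross}
B.~H. Gross.
\newblock Local heights on curves.
\newblock In {\em Arithmetic geometry}, pages 327--339. Springer, New York, 1986.

\bibitem{hriljac}
P. Hriljac.
\newblock Heights and Arakelov's intersection theory.
\newblock {\em Amer. J. Math.}, 107:23--38, 1985.

\bibitem{imsss}
P. Ingram, V. Mah\'e, J.~H. Silverman, K.~E. Stange, and M. Streng.
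\newblock Algebraic divisibility sequences over function fields.
\newblock {\em J. Aust. Math. Soc.}, 92:99--126, 2012. Theorem numbers refer to arXiv:1105.5633.

\bibitem{joneslevy}
R. Jones and A. Levy.
\newblock Eventually stable rational functions.
\newblock {\em Int. J. Number Theory}, 13:2299--2318, 2017.

\bibitem{km}
N.~M. Katz and B. Mazur.
\newblock {\em Arithmetic moduli of elliptic curves}.
\newblock Princeton University Press, Princeton, 1985.

\bibitem{mz}
D. Masser and U. Zannier.
\newblock Torsion anomalous points and families of elliptic curves.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 346:491--494, 2008.

\bibitem{bicyclotomic}
D. Masser and U. Zannier.
\newblock Bicyclotomic polynomials and impossible intersections.
\newblock {\em J. Th\'eor. Nombres Bordeaux}, 25:635--659, 2013.

\bibitem{specialization}
J.~H. Silverman.
\newblock Heights and the specialization map for families of abelian varieties.
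\newblock {\em J. Reine Angew. Math.}, 342:197--211, 1983.

\bibitem{difference}
J.~H. Silverman.
\newblock The difference between the Weil height and the canonical height on elliptic curves.
\newblock {\em Math. Comp.}, 55:723--743, 1990.

\bibitem{stoll}
M. Stoll.
\newblock Simultaneous torsion in the Legendre family.
\newblock arXiv:1410.7070.

\bibitem{thuillier}
A. Thuillier.
\newblock {\em Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}.
\newblock Thesis, Universit\'e de Rennes 1, 2005.

\bibitem{uu}
D. Ulmer and G. Urz\'ua.
\newblock Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geography of surfaces.
\newblock arXiv:1908.02208.

\end{thebibliography}

\end{document}
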